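# Hilbert space is the only non-ergodic separable Banach space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the ergodic conjecture of Ferenczi and Rosendal: if a separable Banach space is not isomorphic to a Hilbert space, then the relation $E_0$ is Borel reducible to isomorphism between its subspaces. In particular, every Banach space not isomorphic to a Hilbert space has at least continuum many pairwise non-isomorphic subspaces. This answers questions of Godefroy and of Johnson.

## 1. Introduction

Scalars are real and subspaces of Banach spaces are closed. A space is *Hilbertian* if it is isomorphic to a Hilbert space.

Gowers [G] and Komorowski and Tomczak-Jaegermann [KT] solved Banach's homogeneous space problem. Their result says that a non-Hilbertian separable space has at least two non-isomorphic infinite-dimensional subspaces. Godefroy asked how many it must have, and Johnson asked whether it can have exactly two (see [CRF, §1.1]).

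Let $E_0$ be the relation of eventual agreement on $2^{\mathbb N}$. A separable space $X$ is *ergodic* if there is a map $\alpha\mapsto Y_\alpha$ from $2^{\mathbb N}$ to the subspaces of $X$, Borel for the Effros structure, such that $Y_\alpha\simeq Y_\beta$ if and only if $\alpha E_0\beta$. Ferenczi and Rosendal [FR1] conjectured the following statement, which is our main result.

**Theorem A.** *Every separable non-Hilbertian Banach space is ergodic.*

**Corollary.** *Let $X$ be a separable infinite-dimensional Banach space. Either $X\simeq\ell_2$, or $X$ has exactly $2^{\aleph_0}$ subspaces up to isomorphism, and these admit no Borel classification by real numbers. In particular, Johnson's question has a negative answer.*

Every non-Hilbertian space has a separable non-Hilbertian subspace, so the lower bound $2^{\aleph_0}$ also holds without separability.

### Previous results

A separable non-Hilbertian space was known to be ergodic in each of the following cases.

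* It has no minimal subspace (Ferenczi [F]). The structure of such spaces was analysed by Ferenczi and Rosendal [FR2] and by Rosendal [R].
* It is asymptotically Hilbertian (Anisca [A2]).
* It is not *near Hilbert*, where near Hilbert means having type $p$ and cotype $q$ for all $p<2<q$ (Cuellar Carrera [C]). That proof uses subspaces failing the approximation property, and by [JS] such subspaces need not exist in general.
* It is an Orlicz sequence space or a Kalton–Peck space (de Rancourt and Kurka [RK]). The case of general twisted Hilbert spaces was left open there.

The strongest general reduction is due to Cuellar Carrera, de Rancourt and Ferenczi [CRF], who adapted the games of [R] to non-Hilbertian subspaces. A non-Hilbertian space is *$d_2$-minimal* if it embeds into each of its non-Hilbertian subspaces. They showed that a counterexample to the conjecture contains a $d_2$-minimal space that either has an unconditional basis or contains no direct sum of two non-Hilbertian subspaces. Both cases remained open, as did Johnson's question.

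### What is new

We settle both cases. Below, UFDD means unconditional finite-dimensional decomposition.

**Theorem B.** *Every $d_2$-minimal space contains a topological direct sum of two non-Hilbertian subspaces.*

**Theorem C.** *Let $X$ be a non-Hilbertian near Hilbert space with a UFDD. Suppose that no non-Hilbertian subspace of $X$ is asymptotically Hilbertian. Then there is a Borel family $(Y_\alpha)_{\alpha\in2^{\mathbb N}}$ of subspaces of $X$, each with an unconditional decomposition into two-dimensional spaces, such that:*

1. *if $\alpha E_0\beta$, then $Y_\alpha\simeq Y_\beta$;*
2. *otherwise, $Y_\alpha$ is not isomorphic to a complemented subspace of $Y_\beta$.*

For Theorem B, we show that a suitable self-embedding is close to two different scalars on two non-Hilbertian subspaces. The use of the boundary of the spectrum goes back to Gowers and Maurey [GM] and to Lemberg's proof of Krivine's theorem [L]. The new point is to make the approximate eigenspaces non-Hilbertian. This is done by *adding* a Euclidean component that absorbs the error.

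For Theorem C, we build spaces out of planes, each carrying four distinguished lines, and show that complemented embeddings detect the cross-ratio of the lines. The use of four unconditional sequences follows [KT]. Parameters were used in related ways to distinguish complex structures by Kalton [Ka] and Anisca [A1]. Our construction must also work in spaces saturated with $\ell_2$, where the main theorem of [KT] gives no information.

## 2. Preliminaries

For a finite-dimensional space $E$, let $d(E)$ be its Banach–Mazur distance to Euclidean space. A space is Hilbertian if and only if $d$ is bounded on its finite-dimensional subspaces. It is *asymptotically Hilbertian* if there is $K$ such that, for every $n$, some finite-codimensional subspace satisfies $d(E)\le K$ for all its $n$-dimensional subspaces $E$.

Apart from classical results, we use only the following two theorems.

**Theorem 2.1** ([CRF, §1.4, Theorem 6.5 and Corollary 5.24]). *Let $X$ be separable and non-Hilbertian.*

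*(a) $X$ has a non-Hilbertian subspace that either has a UFDD or contains no direct sum of two non-Hilbertian subspaces.*

*(b) If $X$ is not ergodic, it has a $d_2$-minimal subspace.*

*(c) If $X$ is $d_2$-minimal, it is not asymptotically Hilbertian.*

**Theorem 2.2** ([C]). *Every separable non-ergodic space is near Hilbert.*

**Proof of Theorem A from Theorems B and C.** Suppose that $X$ is separable, non-Hilbertian and not ergodic. Its subspaces are not ergodic either, so by Theorem 2.1(b) we may assume that $X$ is $d_2$-minimal. Every non-Hilbertian subspace of $X$ is then $d_2$-minimal. By Theorem 2.1(a) and Theorem B, we may assume that $X$ has a UFDD. Theorems 2.1(c) and 2.2 give the remaining hypotheses of Theorem C. Hence $X$ is ergodic, a contradiction. ∎

We write $[N]=\{1,\dots,N\}$. For scalar sequences, $|a|_2$ is the Euclidean norm and $a\cdot b$ is the coordinatewise product. The $\varepsilon_i$ are independent random signs. For a finite family $y=(y_i)$ of vectors, put
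$$\operatorname{sq}(y)=\Big(\sum\|y_i\|^2\Big)^{1/2},\qquad \operatorname{rad}(y)=\Big(\mathbb E\Big\|\sum\varepsilon_iy_i\Big\|^2\Big)^{1/2}.$$
In a space $E$, each of these is at most $d(E)$ times the other. Conversely, by Kwapień's theorem [Kw], a space on which they are uniformly equivalent is Hilbertian. Quantitatively, $d(E)$ is at most the product of the Gaussian type 2 and cotype 2 constants of $E$.

If $E'\subseteq E$ has codimension at most $m$, then $d(E)\le C(m)\,d(E')$. In particular, finite-codimensional subspaces of non-Hilbertian spaces are non-Hilbertian.

For each finite-dimensional $F\subseteq X$ there is a finite-codimensional $X_F\subseteq X$ such that $\|x\|\le2\|x+y\|$ for $x\in F$ and $y\in X_F$. Call a sequence $(G_j)$ of finite-dimensional subspaces a *Mazur sequence* if $G_j\subseteq X_{G_1+\dots+G_i}$ for all $i<j$. It is a finite-dimensional decomposition (FDD) of its closed span. The partial sum projections have norm at most $2$, and the coordinate projections have norm at most $4$.

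**Lemma 2.3.** *Suppose that $X$ is not asymptotically Hilbertian. For every $D$ there is a finite-dimensional $E$ with $d(E)>D$ that has a $2$-isomorphic copy in every finite-codimensional subspace of $X$. If $X$ has an FDD, then $E$ can be chosen to have infinitely many $2$-isomorphic copies with finite, successive supports.*

*Proof.* For some $n$, every finite-codimensional subspace contains an $n$-dimensional space with $d>D$. Take a finite $\frac32$-net, for the Banach–Mazur distance, in the class of such spaces. Some member of the net has a $\frac32$-isomorphic copy in every finite-codimensional subspace. Otherwise, intersecting finitely many subspaces would give a contradiction. The last assertion follows by perturbation. ∎

## 3. Proof of Theorem B

We first isolate the step that produces approximate eigenspaces far from Euclidean space.

**Lemma 3.1.** *Let $S$ be an operator on an infinite-dimensional space $Y$ that is not bounded below on any finite-codimensional subspace. Suppose that for every $\eta\in(0,1)$ there are $y_1,\dots,y_n\in Y$ and $w_1,\dots,w_n>0$ such that:*

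1. *$|w|_2\le\eta$, and $\|\sum b_iSy_i\|\le|w\cdot b|_2$ for all $b$;*
2. *one of $\operatorname{sq}(y)$, $\operatorname{rad}(y)$ is at least $1$, and the other is at most $\eta$.*

*Then for every $\epsilon>0$ there is a non-Hilbertian subspace on which $S$ has norm at most $\epsilon$.*

*Proof.* Fix $\eta$, $y$ and $w$, and let $F=\operatorname{span}(y_i)$. By [LT, I, 2.c.4], the finite-codimensional space $Y_F$ has an infinite-dimensional subspace on which $S$ has norm at most $\sqrt\eta$. By Dvoretzky's theorem, that subspace contains $h_1,\dots,h_n$ with $|b|_2\le\|\sum b_ih_i\|\le2|b|_2$ for all $b$. Put
$$y_i'=y_i+\eta^{-1/2}w_ih_i,\qquad G=\operatorname{span}(y_i').$$

Let $x=\sum b_iy_i$ and $h=\eta^{-1/2}\sum b_iw_ih_i$. Then $\|x\|\le2\|x+h\|$ and $\|h\|\le3\|x+h\|$. Both $\|Sx\|$ and $\|Sh\|$ are at most $\sqrt\eta\,\|h\|$. Thus $\|S|_G\|\le6\sqrt\eta$. Also,
$$\tfrac12\operatorname{sq}(y)\le\operatorname{sq}(y')\le\operatorname{sq}(y)+2\sqrt\eta,$$
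and the same inequalities hold for $\operatorname{rad}$. Hence $d(G)\ge1/(6\sqrt\eta)$.

Intersecting such spaces $G$ with finite-codimensional subspaces, we obtain a Mazur sequence $(G_j)$ with $d(G_j)\ge j$ and $\|S|_{G_j}\|\le2^{-j-2}\epsilon$. Its closed span is as required. ∎

Now let $Y$ be $d_2$-minimal. It is separable, and by Theorem 2.1(c) it is not asymptotically Hilbertian. We may assume that $Y$ does not contain $\ell_1$, since otherwise Theorem B is clear.

### Step 1. Spreading norms

Let $W$ be the vector space of weakly null sequences $x=(x(k))_k$ in $Y$. Call a linear subspace $V\subseteq W$ of at most countable dimension *stable* if, for every tuple $z=(z_1,\dots,z_l)$ in $V$, the limit
$$\|z\|_*=\lim_{\substack{k_1<\dots<k_l\\ k_1\to\infty}}\Big\|\sum_i z_i(k_i)\Big\|$$
exists. It is then a seminorm on $V^l$. For a single sequence, $\|x\|_*=\lim_k\|x(k)\|$.

By Ramsey's theorem and diagonalization, every $V$ of countable dimension becomes stable when all its members are restricted to a suitable common infinite set of indices. Such a restriction preserves all limits that already exist. We make these restrictions without changing notation.

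Replacing an entry $z_i$ by $0$ does not increase $\|z\|_*$. To see this, fix the other indices, leaving a long gap for $k_i$. Then average over $k_i$, with convex coefficients for which the average of the $z_i(k_i)$ has small norm. Consequently, writing $a\cdot z=(a_iz_i)$,
$$\|a\cdot z\|_*\le2\max|a_i|\,\|z\|_*.\tag{3.1}$$

Put $\sigma(z)=(\sum\|z_i\|_*^2)^{1/2}$. We define a second seminorm $\rho$ on $n$-tuples, distinguishing two cases as in Johnson's argument on property (H) (see [P]).

*Case I: $\|\cdot\|_*$ and $\sigma$ are not uniformly equivalent over all tuples in all stable spaces.* Put $\rho(z)=\|z\|_*$.

*Case II: they are uniformly equivalent.* Fix an ordering of $\{-1,1\}^n$ and put
$$\rho(z)=\Big\|\Big(2^{-n/2}\sum_{i=1}^n\varepsilon_iz_i\Big)_{\varepsilon\in\{-1,1\}^n}\Big\|_*.$$
Then $\rho(z)$ is uniformly equivalent to $(\mathbb E\|\sum\varepsilon_iz_i\|_*^2)^{1/2}$.

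In Case II also, $\rho$ and $\sigma$ are not uniformly equivalent. Indeed, take $E$ from Lemma 2.3 and maps $u_k:E\to Y$ with $\|x\|\le\|u_kx\|\le2\|x\|$ whose ranges form a Mazur sequence. By Rosenthal's $\ell_1$ theorem, we may assume that each sequence $(u_kx)_k$ is weakly Cauchy. Then $x\mapsto(u_{2k}x-u_{2k+1}x)_k$ maps $E$ into $W$, and all terms have norm between $\|x\|/2$ and $4\|x\|$. Doing this for $D=1,2,\dots$ gives a stable space with finite-dimensional subspaces arbitrarily far from Euclidean. Kwapień's theorem proves the assertion.

Thus, in both cases, $\rho$ is not uniformly equivalent to $\sigma$, and $\rho(z)=\|\Lambda_nz\|_*$ for a rectangular scalar matrix $\Lambda_n$. By (3.1) in Case I, and by the contraction principle in Case II, there is $C_0\ge1$ such that on every stable space
$$\rho(a\cdot z)\le C_0\max|a_i|\,\rho(z),\qquad C_0^{-1}\|z_i\|_*\le\rho(e_i\cdot z)\le C_0\|z_i\|_*.\tag{3.2}$$

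We now define seminorms $p$ and $q$ according to the way in which equivalence fails.

* **(U)** If $\rho/\sigma$ is unbounded over tuples in stable spaces, put
$$p(z)=\sup_{|a|_2\le1}\rho(a\cdot z),\qquad q(z)=\max_i\|z_i\|_*.$$
* **(L)** Otherwise, enlarge $C_0$ so that $\rho\le C_0\sigma$ on every stable space, and put $p=\sigma$ and $q=\rho$.

In either case $p/q$ is unbounded. For (U), this is seen by normalizing the entries of a tuple with large $\rho/\sigma$. So there are a stable space $V_0$ and tuples $z^m$ in $V_0$ with
$$p(z^m)=1,\qquad q(z^m)\to0.$$

We shall use the following immediate consequence of the definitions. If $\|\Lambda z'\|_*\le c\|\Lambda z\|_*$ for all scalar matrices $\Lambda$, then
$$p(z')\le c\,p(z)\quad\text{and}\quad q(z')\le c\,q(z).\tag{3.3}$$

### Step 2. A non-Hilbertian subspace far from $V_0$

**Lemma 3.2.** *After restricting the indices, there is a non-Hilbertian subspace $Y'\subseteq Y$ such that every tuple $z$ in $V_0$ satisfies*
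$$\liminf_{\substack{k_1<\dots<k_l\\k_1\to\infty}}\operatorname{dist}\Big(\sum_i z_i(k_i),Y'\Big)\ge\tfrac12\|z\|_*.$$

*Proof.* By continuity, it suffices to treat tuples in the rational span of a basis of $V_0$. Enumerate them as $\zeta^1,\zeta^2,\dots$, with lengths $l_1,l_2,\dots$.

For each increasing $s=(k_1,\dots,k_{l_m})$, choose a functional $f_s^m$ of norm at most $1$ that norms $\sum_i\zeta_i^m(k_i)$. Fix a free ultrafilter $\mathcal U$ on $\mathbb N$. For shorter increasing $s$, define by backward recursion
$$f_s^m=w^*\text{-}\lim_{k\to\mathcal U}f^m_{s^\frown k}.$$

Choose $G_1,\kappa_1,G_2,\kappa_2,\dots$ in this order, so that $(G_j)$ is a Mazur sequence, $d(G_j)\ge j$, and $\kappa_1<\kappa_2<\cdots$. For all $m\le j$ and all increasing $s$ with entries in $\{\kappa_1,\dots,\kappa_{j-1}\}$, we require:

* $f_s^m$ vanishes on $G_j$, if $|s|\le l_m$;
* $f^m_{s^\frown\kappa_j}-f_s^m$ has norm at most $2^{-j}$ on $G_1+\dots+G_j$, if $|s|<l_m$.

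There are finitely many requirements at each stage, so the choices are possible. Let $Y'$ be the closed span of the $G_j$, and restrict the indices to $\{\kappa_j: j\ge1\}$.

Fix $m$, and let $s=(\kappa_{j_1},\dots,\kappa_{j_{l_m}})$ be increasing with $j_1\ge m$. The functional $f^m_{s|i}-f^m_{s|(i-1)}$ has norm at most $2^{-j_i}$ on $G_1+\dots+G_{j_i}$ and vanishes on all later $G_j$. Its norm on $Y'$ is therefore at most $2^{1-j_i}$.

It follows that $f_s^m-f_\emptyset^m$ has norm at most $2$ on $Y$ and at most $2^{2-j_1}$ on $Y'$. Since the $\zeta_i^m$ are weakly null, its value at $\sum_i\zeta^m_i(\kappa_{j_i})$ tends to $\|\zeta^m\|_*$ as $j_1\to\infty$. These sums are bounded, so the distance estimate follows. ∎

### Step 3. Two approximate eigenvalues

By $d_2$-minimality there is an isomorphic embedding $T:Y\to Y'\subseteq Y$. It acts termwise on $W$ and on tuples. Restrict the indices so that $V=\sum_{j\ge0}T^jV_0$ is stable.

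On the space of real polynomials $\pi(t)$, define the seminorm
$$|\pi|=\limsup_m\,p(\pi(T)z^m).$$
By (3.3), multiplication by $t$ is bounded and bounded below for this seminorm. By Lemma 3.2 and (3.3),
$$|1-t\pi|\ge\tfrac12\quad\text{for every polynomial }\pi.$$
Factor out the null space and complete. Multiplication by $t$ then induces an operator $\tau$ that is bounded below and not surjective.

Such operators form an open set. Hence the compact set
$$\{\mu\in\mathbb R:\tau-\mu\text{ is not invertible}\}$$
contains a neighbourhood of $0$. Let $\mu_-<0<\mu_+$ be its minimum and maximum. Each $\tau-\mu_\pm$ is a non-invertible limit of invertible operators, so it is not bounded below.

Fix $\mu\in\{\mu_-,\mu_+\}$ and put $S=T-\mu$. For every polynomial $\pi$ we have $q(\pi(T)z^m)\to0$, by (3.3). Therefore, for every $\eta>0$, there is a tuple $z$ in $V$ with
$$p(z)=1,\qquad p(Sz)<\eta,\qquad q(z)<\eta.\tag{3.4}$$

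### Step 4. Conclusion

We check that $S$ satisfies the hypotheses of Lemma 3.1.

Suppose that $S$ were bounded below on a finite-codimensional subspace. Then $\|y\|\le C\|Sy\|+\|Ry\|$ on $Y$, for some constant $C$ and some finite-rank operator $R$. Since $R$ sends weakly null sequences to norm null sequences, (3.3) would give $p(z)\le Cp(Sz)$. This contradicts (3.4).

Now take an $n$-tuple $z$ satisfying (3.4). For $k_1<k_2<\cdots$, put $y_i=\sum_j(\Lambda_n)_{ji}\,z_i(k_j)$. As $k_1\to\infty$,
$$\Big\|\sum b_iy_i\Big\|\to\rho(b\cdot z),\qquad \Big\|\sum b_iSy_i\Big\|\to\rho(b\cdot Sz),$$
uniformly for $|b|_2\le1$. In what follows, $k_1$ is sufficiently large.

In case (U), choose a unit vector $a$ with no zero coordinate and $\rho(a\cdot z)>1/2$. Use the family $a\cdot y=(a_iy_i)$ and the weights $w_i=\eta|a_i|$. By (3.2) and (3.4),
$$\Big\|\sum b_iS(a_iy_i)\Big\|\le|w\cdot b|_2,\qquad \operatorname{sq}(a\cdot y)\le C_0\eta,\qquad \operatorname{rad}(a\cdot y)\ge\frac1{2C_0}.$$

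In case (L), choose $w_i>C_0\|Sz_i\|_*$ with $|w|_2<C_0\eta$. Using $\rho\le C_0\sigma$, (3.2) and (3.4), we get
$$\Big\|\sum b_iSy_i\Big\|\le|w\cdot b|_2,\qquad \operatorname{rad}(y)\le C_0\eta,\qquad\operatorname{sq}(y)\ge\frac1{2C_0}.$$

Multiply the vectors and the weights by $2C_0$. Since $\eta$ is arbitrary, the hypotheses of Lemma 3.1 hold.

Put $\epsilon=(\mu_+-\mu_-)/4$. The lemma gives non-Hilbertian subspaces $Y_\pm$ with $\|(T-\mu_\pm)|_{Y_\pm}\|\le\epsilon$. For $y_\pm\in Y_\pm$,
$$\|(T-\mu_-)(y_++y_-)\|\ge3\epsilon\|y_+\|-\epsilon\|y_-\|\ge2\epsilon\|y_+\|-\epsilon\|y_++y_-\|.$$
So $\|y_+\|$ is bounded by a constant multiple of $\|y_++y_-\|$, and $Y_++Y_-$ is a topological direct sum. This proves Theorem B. ∎

## 4. Euclidean blocks with non-Euclidean sums

In Sections 4–6, $X$ satisfies the hypotheses of Theorem C. We renorm $X$ so that its UFDD is $1$-unconditional. In a space with a $1$-unconditional FDD, a *disjoint family* is a family of nonzero vectors with finite, pairwise disjoint supports.

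Since $X$ is near Hilbert, for each $\delta>0$ there is $K_\delta$ such that every disjoint family $z_1,\dots,z_n$ satisfies
$$K_\delta^{-1}n^{1/2-\delta}\min\|z_i\|\le\Big\|\sum z_i\Big\|\le K_\delta n^{1/2+\delta}\max\|z_i\|.\tag{4.1}$$

We need a form of Krivine's theorem in which the coefficients do not depend on the norm. The indexing by points of an interval follows [L]. Similar geometric weights are used for Orlicz functions in [RK].

**Lemma 4.1.** *For every $N$ there is a nonzero $g\in c_{00}$ with the following property. Let $\|\cdot\|$ be any $1$-unconditional, $1$-spreading norm on $c_{00}$ satisfying (4.1) with the given constants $K_\delta$. If $g_1,\dots,g_N$ are successive copies of $g$, then*
$$\Big\|\sum a_kg_k\Big\|\le9|a|_2\|g\|,\qquad\Big\|\sum_{k\in B}g_k\Big\|\ge\tfrac16|B|^{1/2}\|g\|$$
*for all $a\in\mathbb R^N$ and $B\subseteq[N]$.*

*Proof.* By listing values in the order of the support, we regard the norm as defined on finitely supported functions on $(0,1)$. Choose $m$ with $2^m\ge8N$, and put $\theta=2^{-1/m}$ and $\delta=1/(2m)$.

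Let $Q_s$ be the set of the $2^s$ odd multiples of $2^{-s-1}$ in $(0,1)$, and let $v_s=2^{-s/2}1_{Q_s}$. By (4.1), $\|v_s\|\le K_\delta2^{\delta|s-L|}\|v_L\|$ for all $s$ and $L$. For $L>m$, put
$$g=\sum_{s=0}^{2L}\theta^{|s-L|}v_s,\qquad e=\sum_{s=0}^{m-1}\theta^{|s-L|}v_s+\sum_{s=2L+1}^{2L+m}\theta^{|s-L|}v_s.$$
We have $\|g\|\ge\|v_L\|$ and $2^\delta\theta<1$. So we can fix $L$, independently of the norm, such that $\|e\|\le\|g\|/2$.

Let $J$ be an open dyadic interval of length $2^{-l}$, with $l\le m$. Let $g_J$ be the copy of $g$ under the increasing affine map from $(0,1)$ onto $J$. Then
$$|J|^{1/2}g_J=1_J\sum_{s=l}^{2L+l}\theta^{|s-l-L|}v_s.$$
Since $J$ misses $Q_s$ for $s<l$, we obtain the pointwise inequalities
$$\tfrac12\,g1_J\le|J|^{1/2}g_J\le2(g+e)1_J.\tag{4.2}$$

Suppose $|a|_2=1$. Choose integer powers $\lambda_k$ of $2$ with
$$(a_k^2+1/N)/8<\lambda_k\le(a_k^2+1/N)/4.$$
Then $\lambda_k\ge2^{-m}$ and $\sum2\lambda_k\le1$. So $(0,1)$ contains successive open dyadic intervals $J_k$ of lengths $\lambda_k$. By (4.2),
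$$\Big\|\sum a_kg_k\Big\|\le\sqrt8\,\Big\|\sum|J_k|^{1/2}g_{J_k}\Big\|\le2\sqrt8\,\|g+e\|\le9\|g\|.$$

For the lower bound, let $2^l\le|B|<2^{l+1}$. Summing (4.2) over the dyadic intervals of length $2^{-l}$ gives $g\le e+2^{1-l/2}\sum_Jg_J$, where $e$ accounts for the endpoints. Thus
$$\Big\|\sum_{k\in B}g_k\Big\|\ge\Big\|\sum_Jg_J\Big\|\ge\tfrac14\,2^{l/2}\|g\|\ge\tfrac16|B|^{1/2}\|g\|.\qquad∎$$

Put $c_0=1/100$. A finite disjoint family $H=(h_k)$ is *flat* if
$$\Big\|\sum a_kh_k\Big\|\le|a|_2\quad\text{and}\quad\Big\|\sum_{k\in B}h_k\Big\|\ge c_0|B|^{1/2}$$
for all $a$ and $B$. Its *mean* is $\overline H=|H|^{-1/2}\sum_kh_k$.

Let $P$ be a set of indices of a $1$-unconditional FDD, and let $\mathbf N=(N_j)_{j\ge1}$ be a sequence of positive integers. Let $\mathcal T_{\mathbf N}$ be the tree of finite sequences $s$ with $s_j\in[N_j]$ for all $j\le|s|$. Consider the following two properties.

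**Growth for $\mathbf N$.** For every $R$ there are $d$ and a disjoint family $(h_s)$ supported in $P$, indexed by the $s\in\mathcal T_{\mathbf N}$ with $1\le|s|\le d$, such that:

* $\|\sum_ka_kh_{s^\frown k}\|\le|a|_2$ for all $a$, whenever $|s|<d$;
* whenever $|s|=d$, some $b$ with $|b|_2=1$ satisfies $\|\sum_{j\le d}b_jh_{s|j}\|>R$.

**Decay for $\mathbf N$.** For every $\epsilon>0$ there are flat families $H_1,\dots,H_d$, with pairwise disjoint supports in $P$ and $|H_j|\ge N_j$, and some $b$ with $|b|_2=1$, such that $\|\sum_jb_j\overline H_j\|\le\epsilon$.

We say that $P$ has *growth*, or *decay*, if it has that property for every $\mathbf N$.

**Proposition 4.2.** *There is a space $U$ with a $1$-unconditional FDD, isomorphic to a subspace of $X$, and an infinite family $\mathcal P$ of pairwise disjoint sets of indices, such that either every $P\in\mathcal P$ has growth or every $P\in\mathcal P$ has decay.*

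*Proof.* **First case: some non-Hilbertian $\ell_2$-sum $Z$ of finite-dimensional spaces embeds into $X$.**

The space $Z$ is not asymptotically Hilbertian. By Lemma 2.3, there are finite-dimensional spaces $E_n$ with $d(E_n)>n^2$, each having infinitely many successive $2$-isomorphic copies in $Z$. After thinning, all these copies are disjointly supported. So $(\sum_n\ell_2(E_n))_2$ embeds into $X$.

Let $\gamma_j$ and $\gamma_{j,k}$ denote independent standard Gaussian variables. By Kwapień's theorem, there are finitely many unit vectors $x_j^n\in E_n$ and a unit scalar vector $b^n$ such that $\|\sum_jb_j^n\gamma_jx_j^n\|_{L_2(E_n)}$ is either greater than $n$ or less than $1/n$. Put
$$\Gamma_{n,M}=\operatorname{span}\{\gamma_{j,k}x_j^n:\text{all }j,\ k\le M\}\subseteq L_2(E_n).$$
The displayed basis is $1$-unconditional. By approximation with simple functions, $\Gamma_{n,M}$ embeds $2$-isomorphically into $\ell_2(E_n)$. Hence $U=(\sum_{i,n,M}\Gamma_{n,M})_2$ embeds into $X$. Let $P_i$ be the set of its basis indices with first index $i$.

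If the first alternative holds for infinitely many $n$, then each $P_i$ has growth. Indeed, for large $n$ and $M$, take $h_s=\gamma_{|s|,k(s)}x^n_{|s|}$, where $k$ is injective on each level of the tree. Otherwise each $P_i$ has decay, as witnessed by the families $H_j=(\gamma_{j,k}x_j^n)_{k\le M}$.

**Second case: there is no such $Z$.**

Take $U=X$. There are successive finite intervals of indices whose spans have Euclidean distances tending to infinity. Grouping them gives infinitely many disjoint sets $P$ whose spans $X_P$ are non-Hilbertian.

It suffices to show that each such $P$ has growth or decay. Both properties for $\mathbf N$ become stronger when $\mathbf N$ increases. By taking a coordinatewise maximum, it therefore suffices to prove that, for each fixed $\mathbf N$, one of the two holds.

*Construction of blocks.* Fix $j$ and write $N=N_j$. Let $g=(g(1),\dots,g(l))$ be given by Lemma 4.1 for $N^2$. By Lemma 2.3, choose $E_j$ with $d(E_j)>2lj$ and maps $u_k:E_j\to X_P$ with finite, successive supports and $\|x\|\le\|u_kx\|\le2\|x\|$.

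By Ramsey's theorem, we may assume that
$$\|a\|_x=\lim_{\substack{k_1<k_2<\cdots\\k_1\to\infty}}\Big\|\sum_ia_iu_{k_i}x\Big\|$$
exists for all $a\in c_{00}$ and $x\in E_j$. For $a$ of a fixed length, the convergence is uniform on bounded sets of $(a,x)$. For $x\ne0$, the norm $\|\cdot\|_x$ satisfies the hypotheses of Lemma 4.1.

Renorm $E_j$ by $|x|=\|g\|_x$. This norm lies between $\max_i|g(i)|\,\|x\|$ and $2l\max_i|g(i)|\,\|x\|$, so we now have $d(E_j)>j$.

Put $w_k=\frac1{10}\sum_{i\le l}g(i)u_{kl+i}$. By Lemma 4.1 and uniform convergence, there is $k_0$ such that any $N^2$ of the vectors $w_kx$, $k\ge k_0$, form a flat family whenever $|x|=1$. Define
$$W_{j,k}=N^{-1/2}\sum_{i=1}^Nw_{k_0+kN+i}.$$
For $|x|=1$, these maps have two properties:

* $W_{j,k}x$ is the mean of a flat family of size $N_j$. In particular, $c_0\le\|W_{j,k}x\|\le1$.
* $\|\sum_ka_kW_{j,k}x\|\le|a|_2$ whenever $a$ has at most $N_j$ nonzero entries.

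Do this for every $j$. After thinning each sequence $(W_{j,k})_k$, the ranges of all the $W_{j,k}$ are disjointly supported.

*The dichotomy.* Suppose that both properties fail for $\mathbf N$. Failure of decay gives $\epsilon>0$ such that
$$\Big\|\sum_jW_{j,k_j}x_j\Big\|\ge\epsilon\Big(\sum_j|x_j|^2\Big)^{1/2}\tag{4.3}$$
for all choices of $k_j$ and all finitely nonzero choices of $x_j\in E_j$.

Let $R$ witness the failure of growth. Choose a finite subset $S_j$ of the unit sphere of $E_j$ whose convex hull contains the ball of radius $1/2$. A *position* is a finite sequence $((x_1,k_1),\dots,(x_j,k_j))$ with $x_i\in S_i$. Call it *terminal* if $\|\sum_ib_iW_{i,k_i}x_i\|>R$ for some $b$ with $|b|_2=1$. Extensions of terminal positions are terminal.

Let $\mathcal G$ be the least set of positions that contains the terminal ones and is closed under the following rule. A position belongs to $\mathcal G$ if, for some $x$, its extension by $(x,k)$ belongs to $\mathcal G$ for infinitely many $k$. This inductive definition assigns ordinal ranks to the members of $\mathcal G$.

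Suppose that the empty position belongs to $\mathcal G$. Attach positions to the nodes of $\mathcal T_{\mathbf N}$ recursively, starting with the empty one. The children of a node receive extensions with a common $x$ and with values of $k$ used nowhere else on that level. If the position at the node is not terminal, choose these extensions to have smaller rank. Every infinite branch reaches a terminal position. By König's lemma, all positions on some level $d$ are terminal. Put $h_s=W_{|s|,k}x$, where $(x,k)$ is the last pair attached to $s$. This family contradicts the choice of $R$.

So the empty position is not in $\mathcal G$. For a position outside $\mathcal G$ and any $x$, all but finitely many extensions by $(x,k)$ are outside $\mathcal G$. Since the sets $S_j$ are finite, we can choose $k_1,k_2,\dots$ so that no position with these indices belongs to $\mathcal G$. By convexity,
$$\Big\|\sum_jW_{j,k_j}x_j\Big\|\le2R\Big(\sum_j|x_j|^2\Big)^{1/2}\qquad(x_j\in E_j).$$
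Together with (4.3), this embeds the non-Hilbertian space $(\sum E_j)_2$ into $X$, contrary to the assumption of this case. ∎

## 5. Four independent norms

Fix $U$ and $\mathcal P$ as in Proposition 4.2. An *$n$-system* consists of a finite nonempty set $I$ and a disjoint family $(x_i^r)_{i\in I,\,r\in[n]}$ in $U$. For $a\in\mathbb R^I$, put
$$\nu_0(a)=|a|_2,\qquad\nu_r(a)=\Big\|\sum_ia_ix_i^r\Big\|\quad(r\in[n]).$$
For $r\in[n]$, a set $B\subseteq I$ is *$(r,D)$-dominated* if
$$\nu_r(a)\le D\sum_{0\le s\le n,\ s\ne r}\nu_s(a)\quad\text{for all $a$ supported in }B.$$
The system is *$D$-independent* if $I$ cannot be written as $B_1\cup\dots\cup B_n$ with each $B_r$ being $(r,D)$-dominated.

**Proposition 5.1.** *For every infinite $\mathcal Q\subseteq\mathcal P$ and every $D\ge1$, there is a $D$-independent $4$-system supported in $\bigcup\mathcal Q$.*

*Proof.* In each of the two cases we prove a statement about $n$-systems by induction on $n$, for all $\mathcal Q$, all $D\ge1$ and all $\eta\in(0,1]$. For $n=0$, a singleton $I$ works.

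In the inductive step, we reserve one set $P\in\mathcal Q$ for the new vectors $x_i^{n+1}$. We split the rest of $\mathcal Q$ into countably many infinite subfamilies. This allows us to choose countably many $n$-systems whose supports are disjoint from one another and from $P$.

**Growth case.** We prove that there is a $D$-independent $n$-system with $\sum_{r=1}^n\|x_i^r\|\le\eta$ for every $i$.

For each finite sequence $s$ of positive integers, choose an $n$-system $I_s$ with parameters $2D$ and $2^{-|s|-1}\eta$. Define $\mathbf N$ recursively by
$$N_{j+1}=\max\{|I_s|:s\in[N_1]\times\dots\times[N_j]\}\qquad(j\ge0).$$
Apply growth in $P$ with $R=4D/\eta$, obtaining $d$ and $(h_s)$. For $s\in\mathcal T_{\mathbf N}$ with $|s|<d$, identify $I_s$ with a subset of the children of $s$. Let $I$ be the union of these sets. Keep their vectors $x_i^r$ for $r\le n$, and put $x_i^{n+1}=\frac\eta2h_i$. The norm condition holds because $\|h_i\|\le1$.

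Suppose that $I=B_1\cup\dots\cup B_{n+1}$, with each $B_r$ being $(r,D)$-dominated. On vectors supported in a single $I_s$ we have $\nu_{n+1}\le\nu_0$. So, for $r\le n$, the set $B_r\cap I_s$ is $(r,2D)$-dominated in the $n$-system $I_s$. These $n$ sets cannot cover $I_s$. Hence every $I_s$ meets $B_{n+1}$.

Starting at the root, we can therefore find a branch of length $d$ contained in $B_{n+1}$. Some $b$ supported on this branch satisfies $\nu_0(b)=1$ and $\nu_{n+1}(b)>\eta R/2=2D$. But
$$\sum_{r=1}^n\nu_r(b)\le\sum_{j\ge0}2^{-j-1}\eta\le1.$$
This contradicts the domination of $B_{n+1}$.

**Decay case.** We prove that there are an $n$-system $I$ and a strictly positive $a\in\mathbb R^I$ with $|a|_2=1$ such that:

* $\sum_{r=1}^n\nu_r(a)\le\eta$;
* $|a1_B|_2^2\le1/5$ whenever $B$ is $(r,D)$-dominated for some $r\in[n]$.

For $n=4$, the second condition implies $D$-independence.

Put $c=7D/c_0$. For $j\ge1$, choose $n$-systems $(I_j,a^j)$ with parameters $(1+c)D$ and $2^{-j-1}\eta$. Choose integers $N_j\ge\max_i(a_i^j)^{-2}$. Decay in $P$ gives flat families $H_j$ and a unit vector $b$ with
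$$\Big\|\sum_jb_j\overline H_j\Big\|\le\frac{\eta}{2c}.$$
By unconditionality we may take $b_j\ge0$. Discard the indices $j$ with $b_j=0$.

In $H_j$, choose disjoint subsets $A_i$, $i\in I_j$, with
$$|A_i|=\big\lfloor|H_j|(a_i^j)^2\big\rfloor\ge\tfrac12|H_j|(a_i^j)^2.$$
Let $I$ be the disjoint union of the remaining $I_j$. Keep their vectors $x_i^r$ for $r\le n$, and put
$$x_i^{n+1}=\frac{c}{|H_j|^{1/2}a_i^j}\sum_{h\in A_i}h\quad(i\in I_j),\qquad a=\sum_jb_ja^j.$$
The vector $\sum_ia_ix_i^{n+1}$ is a coordinate projection of $c\sum_jb_j\overline H_j$. Thus $\nu_{n+1}(a)\le\eta/2$. Also $\sum_{r=1}^n\nu_r(a)\le\eta/2$, which proves the first condition.

By flatness, $\nu_{n+1}\le c\,\nu_0$ on vectors supported in a single $I_j$. Suppose that $B$ is $(r,D)$-dominated with $r\le n$. Then $B\cap I_j$ is $(r,(1+c)D)$-dominated in $I_j$, and so $|a^j1_B|_2^2\le1/5$.

If instead $B$ is $(n+1,D)$-dominated, the lower bound in the definition of flatness gives
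$$\frac{cc_0}{\sqrt2}\,|a^j1_B|_2\le\nu_{n+1}(a^j1_B)\le D\sum_{r=0}^n\nu_r(a^j)\le2D.$$
Thus $|a^j1_B|_2^2\le8/49<1/5$. In both cases, multiplying by $b_j^2$ and summing over $j$ proves the second condition. ∎

## 6. Cross-ratios and the proof of Theorem C

For $t\in[3,4]$, define four linear forms on $\mathbb R^2$:
$$\lambda_1^t(x,y)=x,\quad\lambda_2^t(x,y)=y,\quad\lambda_3^t(x,y)=y-x,\quad\lambda_4^t(x,y)=y-tx.$$
Their kernels are spanned by
$$k_1^t=(0,1),\quad k_2^t=(1,0),\quad k_3^t=(1,1),\quad k_4^t=(1,t).$$
The cross-ratios of these four lines, taken in all possible orders, are
$$t,\quad \frac1t,\quad 1-t,\quad \frac1{1-t},\quad \frac t{t-1},\quad \frac{t-1}t.$$
Only the first lies in $[3,4]$. So, if $t\ne t'$, no invertible linear map takes the set of four lines for $t'$ onto the set of four lines for $t$. We need a quantitative form of this fact.

**Lemma 6.1.** *For every $\delta>0$ there is $C_\delta>0$ with the following property. Let $t,t'\in[3,4]$ with $|t-t'|\ge\delta$. Let $A,B$ be $2\times2$ matrices, and suppose that $\lambda_r^t\circ B=\sum_{s=1}^4\beta_{rs}\lambda_s^{t'}$ for each $r\in[4]$. Then*
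$$|\operatorname{tr}BA|\le C_\delta\sum_{r,s=1}^4|\beta_{rs}|\,|\lambda_s^{t'}(Ak_r^t)|.$$

*Proof.* Suppose not. By homogeneity, there is a sequence of such data with $\|B\|=1$ and $\operatorname{tr}BA=2$, along which the sum on the right tends to $0$. We suppress the sequence index and pass to subsequences freely. We may assume that $B\to B_\infty\ne0$, $t\to u$ and $t'\to u'$, where $u\ne u'$.

For each $r$ we have
$$\lambda_r^t(BAk_r^t)=\sum_s\beta_{rs}\lambda_s^{t'}(Ak_r^t)\to0.$$
The cases $r=1,2$ show that the off-diagonal entries of $BA$ tend to $0$. The case $r=3$ then shows that the difference of the diagonal entries tends to $0$. Hence $BA\to\mathrm{Id}$.

Let $\mathcal R=\{r:\lambda_r^u\circ B_\infty\ne0\}$. Any two of the forms are independent, so $|\mathcal R|\ge3$. For $r\in\mathcal R$, we may fix $s(r)$ such that $|\beta_{r,s(r)}|$ stays bounded away from $0$. Then $\lambda_{s(r)}^{t'}(Ak_r^t)\to0$. Thus $Ak_r^t=c_rk_{s(r)}^{t'}+o(1)$, for scalars $c_r$ that may vary along the sequence. Applying $B$ gives
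$$c_rBk_{s(r)}^{t'}\to k_r^u\qquad(r\in\mathcal R).$$
It follows that $r\mapsto s(r)$ is injective on $\mathcal R$, and that $B_\infty k_{s(r)}^{u'}$ is a multiple of $k_r^u$, possibly zero.

The nonzero matrix $B_\infty$ annihilates at most one of the vectors $k_{s(r)}^{u'}$. Its range therefore contains two of the $k_r^u$, so it is invertible. Hence $\mathcal R=[4]$, and $B_\infty$ maps the four lines for $u'$ onto the four lines for $u$. This is impossible. ∎

Split $\mathcal P$ into infinitely many infinite subfamilies. By Proposition 5.1, choose for each $D\in\mathbb N$ a $D$-independent $4$-system $(x_i^r)_{i\in I_D,\,r\in[4]}$, with the index sets and the supports of different systems disjoint. Let $L$ be the closed span of all these vectors. They form a $1$-unconditional basis, so $L$ is a Banach lattice.

Since $L$ embeds into $X$, it has finite cotype. By the Maurey–Khintchine inequality [LT, II, 1.d.6 and 1.f.9], $\mathbb E\|\sum\varepsilon_iu_i\|$ is uniformly equivalent to $\|(\sum|u_i|^2)^{1/2}\|$ for finite families in $L$. Hence there is $K$ such that
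$$\mathbb E\Big\|\sum\varepsilon_iu_i'\Big\|\le K\,\mathbb E\Big\|\sum\varepsilon_iu_i\Big\|\quad\text{whenever }|u_i'|=|u_i|\text{ for all }i.\tag{6.1}$$

For $v\in\mathbb R^2$, write
$$v\otimes_ti=\sum_{r=1}^4\lambda_r^t(v)\,x_i^r,\qquad F(D,t)=\operatorname{span}\{v\otimes_ti:v\in\mathbb R^2,\ i\in I_D\}.$$

**Proposition 6.2.** *Let $t\in[3,4]$ and $J\subseteq\bigcup_{D'} I_{D'}$. For $j\in J$, let $t_j\in[3,4]$ satisfy $|t_j-t|\ge\delta$. Put*
$$Z=\overline{\operatorname{span}}\{w\otimes_{t_j}j:w\in\mathbb R^2,\ j\in J\}.$$
*If operators $A:F(D,t)\to Z$ and $B:Z\to F(D,t)$ satisfy $BA=\mathrm{Id}$, then*
$$8KC_\delta\|A\|\|B\|>D.$$

*Proof.* The planes indexed by $J$ form an unconditional decomposition of $Z$. Define $2\times2$ matrices by
$$A(v\otimes_ti)=\sum_j(A_{ji}v)\otimes_{t_j}j,\qquad B(w\otimes_{t_j}j)=\sum_i(B_{ij}w)\otimes_ti.$$
Then $\sum_jB_{ij}A_{ji}=\mathrm{Id}$ for every $i\in I_D$.

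Let $\varphi_i^r\in F(D,t)^*$ be the functional giving the coefficient of $x_i^r$. Put $u_i^r=A(k_r^t\otimes_ti)$ and
$$m_i^r=\inf\big\{\langle|\psi|,|u_i^r|\rangle:\ \psi\in L^*,\ \psi|_Z=\varphi_i^r\circ B\big\}.$$

*A lower bound.* Fix $i$, and for each $r$ let $\psi^r\in L^*$ extend $\varphi_i^r\circ B$. Evaluating $\psi^r$ at $w\otimes_{t_j}j$ gives
$$\lambda_r^t\circ B_{ij}=\sum_s\psi^r(x_j^s)\,\lambda_s^{t_j}.$$
By Lemma 6.1,
$$2\le\sum_j|\operatorname{tr}B_{ij}A_{ji}|\le C_\delta\sum_{r,j,s}|\psi^r(x_j^s)|\,|\lambda_s^{t_j}(A_{ji}k_r^t)|=C_\delta\sum_r\langle|\psi^r|,|u_i^r|\rangle.$$
Thus $\sum_rm_i^r\ge2/C_\delta$. Consequently, the four sets
$$M_r=\{i\in I_D:m_i^r\ge1/(2C_\delta)\}$$
cover $I_D$.

*An upper bound.* Fix $r$ and a nonnegative vector $a$ supported in $M_r$. Let $f\in L^*$ be a functional of norm at most $1$ that norms $\sum a_ix_i^r$, and put $b_i=|f(x_i^r)|$. Then $\nu_r(a)\le\sum a_ib_i$. By unconditionality, $\|\sum_i\varepsilon_ib_i\varphi_i^r\|\le1$ for every choice of signs $\varepsilon$.

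Extend $(\sum_i\varepsilon_ib_i\varphi_i^r)\circ B$ to $\psi_\varepsilon\in L^*$ with $\|\psi_\varepsilon\|\le\|B\|$. The functional $\psi_i=\mathbb E\,\varepsilon_i\psi_\varepsilon$ extends $b_i\varphi_i^r\circ B$. Therefore $b_im_i^r\le\langle|\psi_i|,|u_i^r|\rangle$.

By changing the signs of coordinates, choose $u_i'\in L$ with $|u_i'|=|u_i^r|$ and $\psi_i(u_i')=\langle|\psi_i|,|u_i^r|\rangle$. By (6.1),
$$\begin{aligned}
\frac{\nu_r(a)}{2C_\delta}&\le\sum_ia_ib_im_i^r\le\sum_ia_i\psi_i(u_i')=\mathbb E\,\psi_\varepsilon\Big(\sum_i\varepsilon_ia_iu_i'\Big)\\
&\le K\|B\|\,\mathbb E\Big\|\sum_i\varepsilon_ia_iu_i^r\Big\|\le K\|A\|\|B\|\,\mathbb E\Big\|\sum_i\varepsilon_ia_i\,k_r^t\otimes_ti\Big\|\\
&\le4K\|A\|\|B\|\sum_{s\in[4],\ s\ne r}\nu_s(a).
\end{aligned}$$
The last line uses $\lambda_r^t(k_r^t)=0$ and $|\lambda_s^t(k_r^t)|\le4$.

All the norms $\nu_s$ are unconditional, so $M_r$ is $(r,\,8KC_\delta\|A\|\|B\|)$-dominated. The sets $M_r$ cover $I_D$, and the system is $D$-independent. Hence this constant exceeds $D$. ∎

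**Proof of Theorem C.** For $n\ge1$ and $e\in\{0,1\}$, put $t_{n,e}=3+1/(2n+e)$. Choose $\delta_n>0$ such that each of $t_{n,0}$ and $t_{n,1}$ is at distance at least $\delta_n$ from every other number in this family. Choose strictly increasing integers $D_n\ge8KC_{\delta_n}n$. For $\alpha\in2^{\mathbb N}$, set
$$Y_\alpha=\overline{\operatorname{span}}\bigcup_nF(D_n,t_{n,\alpha(n)}).$$
We regard these spaces as subspaces of $X$ through the fixed embedding of $U$. Each has an unconditional decomposition into planes. For every open $O\subseteq X$, the set $\{\alpha:Y_\alpha\cap O\ne\emptyset\}$ is open. So the family is Borel.

The dimension of $F(D_n,t)$ is $2|I_{D_n}|$, independently of $t$. If $\alpha E_0\beta$, then $Y_\alpha$ and $Y_\beta$ have a common subspace of the same finite codimension in each. Hence they are isomorphic.

Conversely, suppose that $Y_\alpha$ is isomorphic to a complemented subspace of $Y_\beta$. The spaces $F(D_n,t_{n,\alpha(n)})$ are uniformly complemented in $Y_\alpha$. Their identities therefore factor through $Y_\beta$ as $B_nA_n$, with $\sup_n\|A_n\|\|B_n\|<\infty$.

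If $\alpha(n)\ne\beta(n)$, then every parameter used in $Y_\beta$ is at distance at least $\delta_n$ from $t_{n,\alpha(n)}$. Proposition 6.2 then gives $\|A_n\|\|B_n\|>n$. This can happen for only finitely many $n$, so $\alpha E_0\beta$. ∎

This completes the proof of Theorem A.
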